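# Fourier Transforms of Tame Sets and Typical Discrepancy

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $K\subset\mathbb R^n$ be a bounded semialgebraic, or more generally subanalytic, set with nonempty interior. No convexity, curvature or transversality is assumed. Let $r$ be the largest rank of the Gauss map of its boundary, and put $\theta=r/(2r+2)$. The integer $r$ is shown to determine the following exponents:

- The Fourier transform of the characteristic function of $K$ lies in $L^p$ if, and only if, $p>2(r+1)/(r+2)$. The same holds for its maximal function along rays.

- The number of visits to $K$ of a typical toral translation deviates from its mean with exact exponent $\theta$. Dolgopyat and Fayad asked whether these deviations have a limit law after division by some sequence $a_N$. Any nondecreasing sequence giving a nontrivial limit is proved to equal $N^{\theta+o(1)}$. The existence of the limit law is not established.

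- For almost every lattice, the mean square discrepancy of the dilates of $K$ has exact exponent $n\theta$. This fills the range between polyhedra and curved bodies.

- For almost every lattice, the $d$-dimensional quasicrystal with window $K$ has exact hyperuniformity exponent $d/(r+1)$.

## Notations

**Notations in Euclidean spaces:**

- The Euclidean norm is $|\cdot|$, the Lebesgue measure is $\mathrm{Vol}$, and $\chi_A$ is the characteristic function of $A$.
- A *box* is a closed rectangular parallelepiped of any orientation. Its concentric dilate by $c>0$ is written $cQ$.
- *Definable* means globally subanalytic, unless another structure is named. Cell decomposition, dimension theory, definable choice and uniform finiteness are used as in [12].

**Analytic notations:**

- Set $e(z)=\exp(2i\pi z)$ and $\widehat f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$. The distance from $z\in\mathbb R$ to $\mathbb Z$ is $\|z\|$.
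- The constants implied by $\ll$ and $\asymp$ may depend on $K$ and on fixed auxiliary parameters such as $p$ and $\varepsilon$. In almost sure statements they may also depend on the sample point.

**Lattice notations:**

- The space of unimodular lattices in $\mathbb R^n$ is $X_n$, with invariant probability measure $\mu_n$. The map sending $L$ to its dual $L^*$ preserves $\mu_n$.
- The norm $\|\cdot\|_q$ on a torus $\mathbb R^n/L$ refers to the Haar probability measure.

# 1. Introduction

## 1.1 The General Setup

Let $n\ge2$. The standing assumption is the following.

> $(\mathcal H)$: *the set $K\subset\mathbb R^n$ is nonempty, bounded, subanalytic and equal to the closure of its interior.*

Such a set is called *tame*. Any bounded semialgebraic set with nonempty interior differs from a tame set by a null set.

A point of $\partial K$ is *regular* if, near it, $\partial K$ is a $C^3$ hypersurface whose Gauss map has constant rank. Under $(\mathcal H)$, the boundary separates every ball centred on it, so it has dimension $n-1$ at each of its points. The regular points therefore form a dense, relatively open, definable subset of $\partial K$. Near each of them, $K$ occupies exactly one side of its boundary.

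Let $M_j$ be the set of regular points of rank $j$. The *rank* of $K$ is the affine invariant
$$r=\max\{j: M_j\ne\emptyset\}\in\{0,\dots,n-1\}.$$
Two exponents are attached to it:
$$p_r=\frac{2(r+1)}{r+2}\qquad\text{and}\qquad\theta=1-\frac1{p_r}=\frac r{2(r+1)}.$$
When $r=0$, the quantity $1/\theta$ is read as $\infty$.

Polyhedra have rank $0$, and sets with a point of nonzero Gaussian curvature have rank $n-1$. The intermediate ranks include cones, cylinders and solids bounded by tangent developables. Another example is the unit ball of the operator norm on real $m\times m$ matrices. Its unit normals at regular points are the rank one matrices of norm one, so $r=2m-2$ while $n=m^2$.

## 1.2 Integrability of the Fourier Transform

For which $p$ does $\widehat\chi_K$ belong to $L^p$? For a ball, the answer is $p>2n/(n+1)$. Lebedev [20] showed that this range is sufficient for domains with $C^1$ boundary and exact for those with $C^2$ boundary. For polyhedra, the answer is $p>1$; see Brandolini, Colzani and Travaglini [6].

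Mean square spherical decay, studied most recently in [17], cannot tell these cases apart, since the ball and the cube have the same rate. Stationary phase suggests the exponent $p_r$ when one looks at a single face. It does not control the loci where faces meet, become tangent, focus or drop rank, and for a tame set these can be very degenerate.

Define
$$V(\lambda)=\mathrm{Vol}\{\xi:|\widehat\chi_K(\xi)|>\lambda\}\qquad\text{and}\qquad\Phi_K(\xi)=\sup_{1\le t\le2}|\widehat\chi_K(t\xi)|.$$

**Theorem 1.1** (Level sets and integrability of the Fourier transform). *Let $K$ be tame of rank $r$. For every $\varepsilon>0$ and all small $\lambda>0$,*
$$\lambda^{-p_r}\ \ll\ V(\lambda)\ \ll\ \lambda^{-p_r-\varepsilon}.\tag{1.1}$$
*Each of the functions $\widehat\chi_K$ and $\Phi_K$ lies in $L^p(\mathbb R^n)$ if, and only if, $p>p_r$.*

*If $K$ is semialgebraic and $p>p_r$, then*
$$\|\widehat\chi_K\|_p\le C\cdot\mathrm{Vol}(\operatorname{conv}K)^{1-1/p},\tag{1.2}$$
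*where $C$ depends only on $n$, on $p$, and on the number and degrees of the polynomials defining $K$.*

The upper bound in (1.1) fails for $\varepsilon=0$: a square has $V(\lambda)\asymp\lambda^{-1}\log(1/\lambda)$. To the best of the author's knowledge, no general result of this kind was available for $0<r<n-1$.

The proof covers the boundary by thin boxes following its rulings, rescales each box and starts again. Such boxes appear in the work of Seeger, Sogge and Stein [22], where the rulings are assumed to form a smooth fibration. Here that assumption is replaced by uniform parametrisation, and the rescaling at a fixed ratio follows Yomdin [26].

## 1.3 Ergodic Sums of Toral Translations

Given $L\in X_n$, let $f_L=\sum_{l\in L}\chi_K(\cdot+l)$. For $\alpha,x\in\mathbb R^n/L$, set
$$D_N(x)=\sum_{k=0}^{N-1}f_L(x+k\alpha)-N\,\mathrm{Vol}(K).$$

Kesten [19] obtained a Cauchy limit law for intervals on the circle. Dolgopyat and Fayad proved limit laws for randomly dilated analytic strictly convex bodies, with normalisation $N^{(n-1)/(2n)}$ [9], and for random boxes, with normalisation $(\log N)^n$ [10].

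In [11] they ask whether every semialgebraic set admits a sequence $a_N$ such that $D_N/a_N$ has a limit law for a random translation of a random torus; see also [14]. The first obstacle is that the size of $D_N$ has to be found. The next two statements determine it.

**Theorem 1.2** (Discrepancy exponent on the standard torus). *Let $K\subset[0,1]^n$ be tame with $\mathrm{Vol}(K)<1$, and let $L=\mathbb Z^n$. For almost every $\alpha$ and every $q$ with $1\le q<1/\theta$,*
$$\|D_N\|_q=N^{\theta+o(1)}\qquad\text{as }N\to\infty.$$

Let $\mathbb P$ be the law of $(L,\alpha)$ when $L$ is distributed according to $\mu_n$ and $\alpha$ is uniform in $\mathbb R^n/L$.

**Theorem 1.3** (Deviation exponent and normalisation on a random torus). *Let $K$ be tame.*

1. *For $\mathbb P$-almost every $(L,\alpha)$ and almost every $x$,*
$$\limsup_{N\to\infty}\frac{\log|D_N(x)|}{\log N}=\theta.$$
2. *Let $(L,\alpha)$ have a law absolutely continuous with respect to $\mathbb P$, and let $x$ be uniform. Let $(a_N)$ be positive and nondecreasing. If $D_N/a_N$ converges in law to a limit other than the Dirac mass at $0$, then $a_N=N^{\theta+o(1)}$.*

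This is only part of the answer to the question of Dolgopyat and Fayad. It identifies the power of $N$ for every semialgebraic set. It does not identify slowly varying factors, and it does not prove that a limit law exists.

## 1.4 Lattice Points and Quasicrystals

Given $L\in X_n$ and $t\ge1$, define on $\mathbb R^n/L$ the function
$$\Delta_t(x)=\#\big(L\cap(tK+x)\big)-t^n\,\mathrm{Vol}(K).$$

For smooth, positively curved convex bodies, the bound $\|\Delta_t\|_2\ll t^{(n-1)/2}$ goes back to Kendall [18]. Brandolini, Colzani, Gigante and Travaglini [5] extended it to $L^q$ for $q<2n/(n-1)$ by means of the Hausdorff–Young inequality, which is used in the same way below. For polyhedra and almost every lattice, Skriganov [25] proved a logarithmic bound. For general families of sets, Schmidt's metric theory [23] gives the exponent $n/2$.

**Theorem 1.4** (Discrepancy exponent for almost every lattice). *Let $K$ be tame. For $\mu_n$-almost every $L$ and every $q$ with $1\le q<1/\theta$,*
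$$\limsup_{t\to\infty}\frac{\log\|\Delta_t\|_q}{\log t}=n\theta=\frac{nr}{2(r+1)}.$$

Now let $d\ge1$ and $\Gamma\in X_{d+n}$. Project to $\mathbb R^d$ those points of $\Gamma$ whose last $n$ coordinates lie in $K$. This gives the cut-and-project set with window $K$. By Hof's formula [16], for generic $\Gamma$, its diffraction measure gives the punctured ball of radius $\rho$ the mass
$$\sigma_\Gamma(\rho)=\sum_{\substack{(\zeta,\xi)\in\Gamma^*\setminus\{0\}\\ |\zeta|\le\rho}}|\widehat\chi_K(\xi)|^2.$$

The set is *hyperuniform* if $\sigma_\Gamma(\rho)=o(\rho^d)$. Björklund and Hartnick [4] proved this for generic lattices, with a power saving, under a pointwise decay assumption on $\widehat\chi_K$. That assumption fails as soon as the window has a flat face. For tame windows it can be dropped, and the saving can be computed exactly.

**Theorem 1.5** (Hyperuniformity exponent of generic quasicrystals). *Let $K$ be tame. For $\mu_{d+n}$-almost every $\Gamma$,*
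$$\sigma_\Gamma(\rho)=\rho^{\,d+\frac d{r+1}+o(1)}\qquad\text{as }\rho\to0.$$

## 1.5 Structure of the Paper

The table locates each proof and the intermediate statements on which it rests.

| Statement | Proof | Intermediate statements |
|---|---|---|
| Theorem 1.1 | Sections 2 and 3 | Propositions 2.3, 2.4 and 3.1 |
| Theorem 1.2 | Sections 4.1 and 4.2 | Propositions 3.1 and 4.1 |
| Theorem 1.3 | Section 4.3 | Propositions 4.1 and 4.3 |
| Theorems 1.4 and 1.5 | Section 5 | Lemma 4.2 |

# 2. Upper Bounds for the Fourier Transform

This section proves the upper bounds in Theorem 1.1.

## 2.1 Covering the Boundary along its Rulings

The first lemma is classical; see [15]. Its short proof is included.

**Lemma 2.1.** *Let $h$ be a $C^3$ function on an open ball $U$ whose Hessian $h''$ has constant rank. For each $a\in U$, both $\nabla h$ and $\ker h''$ are constant on $(a+\ker h''(a))\cap U$.*

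*Proof.* Apply the constant rank theorem to $\nabla h$ near $a$. The local fibre through $a$ is a connected manifold tangent to $\ker h''$. The local image is a manifold, and its tangent space at $\nabla h(a)$ is the range of $h''(b)$ for every $b$ in that fibre.

Since $h''$ is symmetric, its kernel is constant along the fibre. The fibre is thus an open piece of $a+\ker h''(a)$.

It follows that the points of $(a+\ker h''(a))\cap U$ where $\nabla h$ and $\ker h''$ have the same values as at $a$ form an open subset. This subset is also closed, by continuity. The conclusion follows by connectedness. ∎

For $x\in M_j$, let $\nu(x)$ be the outer unit normal, and set
$$\ell_x(y)=\nu(x)\cdot(y-x),\qquad F_x=x+\ker d\nu_x.$$
The affine space $F_x$ has dimension $n-1-j$ and lies in $\{\ell_x=0\}$. By Lemma 2.1, a neighbourhood of $x$ in $F_x$ is contained in $M_j$, and the pair $(F_y,\ell_y)$ is constant on it. Consequently,
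$$\dim\{(F_x,\ell_x):x\in M_j\}\le j.\tag{2.1}$$

The Yomdin–Gromov lemma is needed in the uniform form given by Pila and Wilkie [21, §5].

> *Consider a definable family of uniformly bounded sets of dimension at most $j$. There is a constant $C$ such that each member is the union of the images of at most $C$ definable $C^1$ maps on $(0,1)^j$ with derivatives bounded by $C$.*

**Lemma 2.2** (Uniform covering). *There is a constant $C\ge1$ with the following property. For every invertible affine map $g$ and every $\eta\in(0,1)$, the set $\partial(gK)\cap[-1,1]^n$ is covered by families of boxes $\mathcal Q_0,\dots,\mathcal Q_r$ such that:*

- *the family $\mathcal Q_j$ has at most $C\eta^{-j}$ members;*
- *each member of $\mathcal Q_j$ has one side of length $C\eta^2$, $j$ sides of length $C\eta$, and $n-1-j$ sides of length $C$.*

*For semialgebraic $K$, the constant depends only on $n$ and on the number and degrees of the defining polynomials.*

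*Proof.* In this proof, $M_j$, $F_x$ and $\ell_x$ refer to the set $gK$. Boxes are closed and regular points are dense, so it suffices to cover $M_j\cap[-2,2]^n$ for each $j\le r$.

Encode a pair $(F,\ell)$ by three items: the orthogonal projection $\Pi$ onto the direction of $F$, the point $b$ of $F$ nearest the origin, and the coefficients of $\ell$. The pairs arising from $M_j\cap[-2,2]^n$ form a uniformly bounded set depending definably on $g$. By (2.1), this set has dimension at most $j$.

Parametrise it by $O(1)$ maps $\sigma$ as above, and cut $(0,1)^j$ into $O(\eta^{-j})$ cubes of side at most $\eta$. Fix one map $\sigma$, one cube, and a point $t_0$ of that cube.

Let $x\in M_j\cap[-2,2]^n$ satisfy $(F_x,\ell_x)=\sigma(t_1)$ for some $t_1$ in the cube. Write
$$(F_s,\ell_s)=\sigma\big(t_0+s(t_1-t_0)\big),\qquad0\le s\le1.$$
All coordinates of this path have derivative $O(\eta)$. The vector $(I-\Pi_s)(x-b_s)$ vanishes at $s=1$, whence
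$$\operatorname{dist}(x,F_s)\ll\eta\qquad(0\le s\le1).\tag{2.2}$$

Next, the affine function $\dot\ell_s$ vanishes on $F_s$ for all but finitely many $s$. To see this, use definable choice to select $x_s\in M_j$ whose pair is $(F_s,\ell_s)$. The curve $x_s$ is $C^1$ outside a finite set. Differentiating $\ell_s(x_s)=0$ and using $\nu(x_s)\cdot\dot x_s=0$ gives $\dot\ell_s(x_s)=0$. The gradient of $\dot\ell_s$ is $d\nu(\dot x_s)$, which is orthogonal to $\ker d\nu$ because the shape operator is symmetric. This proves the claim.

The gradient of $\dot\ell_s$ is also $O(\eta)$. With (2.2), the claim gives $|\dot\ell_s(x)|\ll\eta^2$. Since $\ell_1(x)=0$, integration yields $|\ell_0(x)|\ll\eta^2$.

Thus $x$ lies in the set defined by
$$|y|\ll1,\qquad\operatorname{dist}(y,F_0)\ll\eta,\qquad|\ell_0(y)|\ll\eta^2.$$
As $F_0\subset\{\ell_0=0\}$, this set is contained in a box of the required shape.

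For the last assertion, note that the semialgebraic sets of bounded complexity form finitely many definable families. ∎

## 2.2 Iteration and Level Sets

**Proposition 2.3.** *For every $\varepsilon>0$ and all $\lambda\in(0,1/2)$, one has $V(\lambda)\ll\lambda^{-p_r-\varepsilon}$. Moreover, (1.2) holds.*

*Proof.* By John's theorem, an affine change of variables ensures that $K\subset[-1/2,1/2]^n$ and $\mathrm{Vol}(\operatorname{conv}K)\asymp1$. Fix a real $s$ with $r/(r+2)<s<1$.

*Step 1: a tree of cells.* A *cell* is a parallelepiped $B$ together with an affine map $g_B$ sending it onto $[-1,1]^n$. The root cell is $B_0=[-1,1]^n$, with the identity map.

Given a cell $B$, apply Lemma 2.2 with $g=g_B$ and with a small constant $\eta$. Cut the long sides of the resulting boxes into a bounded number of equal parts. This yields boxes $Q_1,\dots,Q_I$ covering $\partial(g_BK)\cap[-1,1]^n$ such that each $3Q_i$ has diameter at most $1$.

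The *children* of $B$ are the cells $B_i=g_B^{-1}(3Q_i)$. Their maps are $g_{B_i}=a_i\circ g_B$, where $a_i$ is an affine map sending $3Q_i$ onto $[-1,1]^n$. The linear part of $a_i^{-1}$ has norm at most $1$. Furthermore,
$$\sum_i\left(\frac{\mathrm{Vol}B_i}{\mathrm{Vol}B}\right)^s\ll\sum_{j=0}^r\eta^{(j+2)s-j}\ll\eta^{(r+2)s-r}.$$
The last exponent is positive. Fix $\eta$ once and for all so that the left-hand side is at most $1/2$. Then each child has at most half the volume of its parent, and
$$\sum_{\text{all cells }B}(\mathrm{Vol}B)^s\ll1.\tag{2.3}$$

*Step 2: weights.* Let $0\le\varphi\le1$ be a smooth function, equal to $1$ on $[-2/3,2/3]^n$ and supported in $(-1,1)^n$. For the boxes attached to a cell $B$, set
$$\varphi_i=\varphi\circ a_i,\qquad\kappa_i=\varphi_i\prod_{k<i}(1-\varphi_k),\qquad\kappa_0=\prod_{k=1}^I(1-\varphi_k).$$
The functions $\kappa_0,\dots,\kappa_I$ are nonnegative and sum to $1$. Since $\eta$ is fixed, their derivatives of each order are bounded independently of $B$. Also, $\kappa_0$ vanishes near $\partial(g_BK)\cap[-1,1]^n$.

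Starting from $w_{B_0}=\varphi$, define
$$w_{B_i}=w_B\cdot(\kappa_i\circ g_B),\qquad u_B=w_B\cdot(\kappa_0\circ g_B)\cdot\chi_K.$$
Then $w_B$ is supported in $B$, and
$$w_B\chi_K=u_B+\sum_iw_{B_i}\chi_K.\tag{2.4}$$

Let $B$ have depth $k$, and put $U_B=u_B\circ g_B^{-1}$. This function is supported in $[-1,1]^n$. Near any point it either vanishes or is a product of $k+2$ of the above cutoffs, each composed with an affine map whose linear part has norm at most $1$. Its derivatives of order $m$ are therefore $O_m((k+2)^m)$, and
$$|\widehat U_B(\zeta)|\ll_m\left(\frac{k+2}{|\zeta|}\right)^m\qquad\text{for every }m.\tag{2.5}$$

*Step 3: stopping at volume $\lambda$.* Let $\mathcal L$ be the set of cells of volume at least $\lambda$. Let $\mathcal S$ be the set of their children which are not in $\mathcal L$. Cells in $\mathcal L$ have depth $O(\log(1/\lambda))$, and (2.3) shows that there are $O(\lambda^{-s})$ of them. Iterating (2.4) gives
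$$\chi_K=\sum_{B\in\mathcal L}u_B+u,\qquad\text{where}\quad u=\chi_K\sum_{B\in\mathcal S}w_B.$$
All terms are nonnegative, so $0\le u\le1$. By (2.3),
$$\|u\|_2^2\le\sum_{B\in\mathcal S}\mathrm{Vol}B\ll\lambda^{1-s}.\tag{2.6}$$

Let $A_B$ be the linear part of $g_B^{-1}$. Then $|\det A_B|\asymp\mathrm{Vol}B$ and
$$|\widehat u_B(\xi)|=|\det A_B|\cdot|\widehat U_B(A_B^T\xi)|.$$
Given $\delta>0$, define
$$E=\bigcup_{B\in\mathcal L}\{\xi:|A_B^T\xi|\le\lambda^{-\delta}\}.$$
Its volume is $O(\lambda^{-1-s-n\delta})$.

By (2.5) with $m$ large, each $\widehat u_B$ with $B\in\mathcal L$ has $L^2$ norm $O(\lambda^2)$ outside $E$. Their sum thus has norm $O(\lambda)$ there. Together with (2.6) and Plancherel's theorem, this gives
$$\int_{\mathbb R^n\setminus E}|\widehat\chi_K|^2\ll\lambda^{1-s}.$$
By Chebyshev's inequality,
$$V(\lambda)\ll\mathrm{Vol}E+\lambda^{-1-s}\ll\lambda^{-1-s-n\delta}.$$
Since $p_r=1+r/(r+2)$, the first assertion follows on taking $s$ close to $r/(r+2)$ and $\delta$ small.

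Under the normalisation, $|\widehat\chi_K|\le1$, so that $\|\widehat\chi_K\|_p\ll1$ for $p>p_r$. The only constant depending on $K$ was that of Lemma 2.2. Both sides of (1.2) scale in the same way under affine maps, and (1.2) follows. ∎

## 2.3 Tomography and the Maximal Function along Rays

The passage from $\widehat\chi_K$ to $\Phi_K$ uses the fact that hyperplane section functions change monotonicity a bounded number of times, uniformly in the direction. This way of applying o-minimality to oscillatory integrals is found in Basu, Guo, Zhang and Zorin-Kranich [3] and in Adiceam and Marmon [1, §6.2].

**Proposition 2.4.** *For $1\le p<\infty$, one has $\|\Phi_K\|_p\ll\|\widehat\chi_K\|_p$.*

*Proof.* Let $\psi$ be the $n$-th finite difference, with step $1/4$, of the function $c\mapsto\max\{0,1-4|c|\}$. It is continuous, semialgebraic and compactly supported. Its Fourier transform does not vanish on $[1,2]$, and
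$$|\widehat\psi(s)|\ll\min\{|s|^n,|s|^{-2}\}.$$
Define the smoothed section function
$$H_\xi(c)=\int_K\psi(c-\xi\cdot x)\,dx,\qquad\text{so that}\qquad\widehat H_\xi(t)=\widehat\psi(t)\,\widehat\chi_K(t\xi).$$

Parametric integrals of globally subanalytic functions are definable in $\mathbb R_{\mathrm{an},\exp}$ [8], and this structure is o-minimal [13]. Hence the real line splits into a number of intervals, bounded independently of $\xi$, on each of which $H_\xi$ is monotonic.

The function $H_\xi$ is continuous with compact support, so its total variation is $O(\sup|H_\xi|)$. Integration by parts then gives $|\widehat H_\xi(t)|\ll\sup|H_\xi|$ for $1\le t\le2$. By Fourier inversion,
$$\Phi_K(\xi)\ll\sup|H_\xi|\le\int_{\mathbb R}|\widehat\psi(s)|\cdot|\widehat\chi_K(s\xi)|\,ds.$$
Minkowski's inequality concludes the proof, because $\int|\widehat\psi(s)|\,|s|^{-n/p}\,ds<\infty$. ∎

# 3. Lower Bounds for the Fourier Transform

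Two settings are treated together.

- In the *continuous case*, $f=\chi_K$ and $\mathfrak m$ is the Lebesgue measure.
- In the *discrete case*, $K$ is as in Theorem 1.2, $f=f_{\mathbb Z^n}$, and $\mathfrak m$ is the counting measure on $\mathbb Z^n$.

In both cases $f$ is bounded, and every Schwartz function $g$ satisfies
$$\int_{\mathbb R^n}f\,\overline g=\int\widehat\chi_K\,\overline{\widehat g}\;d\mathfrak m.\tag{3.1}$$

**Proposition 3.1.** *There are constants $c,C>0$ such that, for all large $R$,*
$$\mathfrak m\big\{\xi:R\le|\xi|\le CR,\ |\widehat\chi_K(\xi)|>cR^{-1-r/2}\big\}\gg R^{r+1}.$$

*Proof.* The argument tests $f$ against functions of Knapp type.

*Step 1: coordinates.* Choose a point of $M_r$. In the discrete case, choose it in the open unit cube, where $f=\chi_K$. This is possible when $r\ge1$, since a piece of boundary lying in a facet of the cube has rank $0$. It is also possible when $r=0$, since $0<\mathrm{Vol}K<1$.

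In orthonormal coordinates $(x',x_n)$ centred at this point, $K$ is locally the set $\{x_n\ge h(x')\}$. Here $h(0)=0$, $\nabla h(0)=0$, and $h''$ has constant rank $r$. Let $\mathcal A$ be a small ball around $0$ in the range of $h''(0)$. The map $\nabla h$ is bi-Lipschitz on $\mathcal A$.

For $a\in\mathcal A$, introduce volume preserving affine coordinates $(u,v,w)$ by
$$x'=a+u+v,\qquad w=x_n-h(a)-\nabla h(a)\cdot(u+v),$$
where $v\in\ker h''(a)$ and $u\perp\ker h''(a)$. By Lemma 2.1 and Taylor's formula, the boundary satisfies $|w|\ll|u|^2$ for $u,v$ in a fixed neighbourhood of $0$, uniformly in $a$.

*Step 2: test functions.* Let $\psi$ be a nonzero Schwartz function on $\mathbb R$ with $\widehat\psi\ge0$ supported in $[1,2]$. Then
$$\int_0^\infty\psi=-\frac1{2i\pi}\int\frac{\widehat\psi(s)}s\,ds\ne0.$$
Let $\beta$ be a radial Schwartz function on $\mathbb R^{n-1}$ with $\int\beta=1$ and with $\widehat\beta$ supported in the unit ball. For $\eta>0$, set
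$$g_a=\psi(Rw)\,\beta(Y),\qquad\text{where}\quad Y=\eta^{-1}(R^{1/2}u+v).$$

Write $W=Rw$. For $\eta$ small and $R$ large, $f$ equals $\chi_{\{W>0\}}$ in the region
$$|Y|\le\eta^{-1/2},\qquad C'\eta<|W|\le R^{1/2},$$
where $C'$ is a constant. It follows that
$$\eta^{1-n}R^{1+r/2}\int f\,\overline{g_a}\ \longrightarrow\ \int_0^\infty\overline\psi$$
as $\eta\to0$ and $R\to\infty$, uniformly in $a$. Fix $\eta$ small. Then $|\int f\,\overline{g_a}|\gg R^{-1-r/2}$ for all large $R$.

On the other hand, $|\widehat g_a|\ll R^{-1-r/2}$. The function $\widehat g_a$ is supported in the set $P_a$ of those $\xi$ such that:

- $R\le\xi_n\le2R$;
- the component of $\xi'+\xi_n\nabla h(a)$ in $\ker h''(a)$ is $O(1)$;
- its component orthogonal to $\ker h''(a)$ is $O(R^{1/2})$.

In both cases $\mathfrak m(P_a)\ll R^{1+r/2}$. By (3.1),
$$\int_{P_a}|\widehat\chi_K|\,d\mathfrak m\gg1.$$

*Step 3: counting.* On $P_a$ one has $\xi'/\xi_n=-\nabla h(a)+O(R^{-1/2})$. One can therefore select $\asymp R^{r/2}$ points $a$ for which the sets $P_a$ are pairwise disjoint. Their union $P$ lies in $\{R\le|\xi|\le CR\}$ and satisfies
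$$\mathfrak m(P)\ll R^{r+1},\qquad\int_P|\widehat\chi_K|\,d\mathfrak m\gg R^{r/2}.$$
For $c$ small, at least half of this integral comes from the subset $P'$ where $|\widehat\chi_K|>cR^{-1-r/2}$.

Every line meets $K$ in a bounded number of intervals. Hence $\mathrm{Vol}(K\triangle(K+y))\ll|y|$. By Parseval's identity,
$$\int|\widehat\chi_K(\xi)|^2\,|e(\xi\cdot y)-1|^2\,d\mathfrak m\ll|y|.$$
Averaging over $|y|\le1/R$ gives
$$\int_{|\xi|\ge R}|\widehat\chi_K|^2\,d\mathfrak m\ll R^{-1}.$$
The Cauchy–Schwarz inequality now yields $R^r\ll\mathfrak m(P')R^{-1}$, as required. ∎

*Completion of the proof of Theorem 1.1.* Note that $(1+r/2)p_r=r+1$. Proposition 3.1 with $\lambda=cR^{-1-r/2}$ thus gives the lower bound in (1.1).

It also shows that the integral of $|\widehat\chi_K|^{p_r}$ over $\{R\le|\xi|\le CR\}$ is bounded below for all large $R$. Being bounded, $\widehat\chi_K$ lies in no $L^p$ with $p\le p_r$. Neither does $\Phi_K\ge|\widehat\chi_K|$.

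The remaining claims follow from Propositions 2.3 and 2.4. ∎

# 4. Toral Translations

This section establishes Theorems 1.2 and 1.3. The function $D_N$ has mean zero. Its Fourier coefficient at $\xi\in L^*\setminus\{0\}$ is
$$\widehat\chi_K(\xi)\,S_N(\xi\cdot\alpha),\qquad\text{where}\quad S_N(z)=\sum_{k=0}^{N-1}e(kz).$$
The following bounds are elementary:
$$|S_N(z)|\le\min\{N,\|z\|^{-1}\},\qquad|S_N(z)|\ge\frac{2N}\pi\quad\text{if }\|z\|\le\frac1{2N}.\tag{4.1}$$
For uniform $\alpha$, each $\xi\cdot\alpha$ is uniform modulo $1$. Two such variables are independent when the frequencies are not parallel.

## 4.1 Upper Bounds on a Fixed Torus

Summability of Fourier coefficients is a standard route to metric bounds for Kronecker sequences; see for instance [7].

**Proposition 4.1.** *Fix $L\in X_n$. For almost every $\alpha$, every $\varepsilon>0$ and every $q$ with $1\le q<1/\theta$, one has $\|D_N\|_q\ll N^{\theta+\varepsilon}$. Moreover, $D_N(x)\ll N^{\theta+\varepsilon}$ for almost every $x$.*

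*Proof.* Let $p\in(p_r,2)$. If $\varphi$ is a smooth compactly supported function equal to $1$ on $K$, then $\widehat\chi_K=\widehat\chi_K*\widehat\varphi$. Hölder's inequality and Theorem 1.1 give
$$\sum_{\xi\in L^*}|\widehat\chi_K(\xi)|^p\ll_L\|\widehat\chi_K\|_p^p<\infty.$$
The quantity
$$Z_N(\alpha)=\sum_{\xi\in L^*\setminus\{0\}}|\widehat\chi_K(\xi)|^p\min\{N,\|\xi\cdot\alpha\|^{-1}\}^p$$
is nondecreasing in $N$ and has mean $O(N^{p-1})$. The Borel–Cantelli lemma, applied along powers of $2$, shows that $Z_N\ll N^{p-1+\varepsilon}$ almost surely.

When $p$ is close to $p_r$, one has $q\le p/(p-1)$. The Hausdorff–Young inequality then gives $\|D_N\|_q\le Z_N^{1/p}$. Letting $p$ decrease to $p_r$ along a sequence proves the first claim.

For the second, choose $q<1/\theta$ with $q\ge1$ and $1/q\le\theta+\varepsilon$. Expanding $N\le2^k$ in base $2$ gives
$$\max_{N\le2^k}|D_N(x)|\le\sum_{j=0}^k\ \max_{0\le i<2^{k-j}}|D_{2^j}(x+i2^j\alpha)|.$$
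The $L^q$ norm of the right-hand side is at most
$$\sum_{j=0}^k2^{(k-j)/q}\|D_{2^j}\|_q\ll(k+1)\,2^{k(\theta+\varepsilon)}.$$
Another application of the Borel–Cantelli lemma completes the proof. ∎

## 4.2 Resonances on the Standard Torus

*Proof of Theorem 1.2.* Only the lower bound for $q=1$ remains. Fix $\varepsilon>0$. Let $N$ be a large power of $2$, and define $R$ by $R^{r+1}=N^{1+\varepsilon}$.

Let $E\subset\mathbb Z^n$ be the set in the discrete case of Proposition 3.1. Put $\delta=1/(4N)$ and
$$X(\alpha)=\#\{\xi\in E:\|\xi\cdot\alpha\|\le\delta\}.$$
Then $\mathbb EX=2\delta\,\#E\gg N^\varepsilon$.

Only parallel frequencies contribute to the variance of $X$. Write them as $a\xi_0$ and $b\xi_0$, with $\xi_0$ primitive, $a\ge1$ and $|b|\asymp a$. Put $a'=a/\gcd(a,b)$.

The $m$-th Fourier coefficient of $\chi_{\{\|z\|\le\delta\}}$ is $O(\min\{\delta,1/|m|\})$. By Parseval's identity, the covariance of the two corresponding events is
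$$\ll\sum_{k\ge1}\min\Big\{\delta,\frac1{ka'}\Big\}^2\ll\frac\delta{a'}=\delta\,\frac{\gcd(a,b)}a.$$
Summing over $b$ gives $O(\delta\,\tau(a))$, where $\tau$ is the divisor function. As $a\ll R$, it follows that $\operatorname{Var}X\ll N^{\varepsilon/2}\,\mathbb EX$.

By Chebyshev's inequality, $X$ vanishes with probability $O(N^{-\varepsilon/2})$. Hence, for almost every $\alpha$, one has $X\ge1$ for all large powers of $2$.

Take a frequency $\xi$ counted by $X$. For $N\le N'\le2N$, the bound (4.1) yields
$$\|D_{N'}\|_1\ge|\widehat\chi_K(\xi)\,S_{N'}(\xi\cdot\alpha)|\gg NR^{-1-r/2}=N^{\theta-\varepsilon/p_r}.$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 4.3 The Case of a Random Torus

Two facts on random lattices are needed from now on.

**Lemma 4.2** (Siegel [24]; Athreya and Margulis [2, Theorem 2.2]). *Let $m\ge2$. For every Borel function $F\ge0$ on $\mathbb R^m$,*
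$$\int_{X_m}\ \sum_{\xi\in L\setminus\{0\}}F(\xi)\,d\mu_m(L)=\int_{\mathbb R^m}F.$$
*For every Borel set $A\subset\mathbb R^m\setminus\{0\}$ of finite positive volume,*
$$\mu_m\{L:L\cap A=\emptyset\}\ll_m\frac1{\mathrm{Vol}A}.$$

Because of the $\varepsilon$ in (1.1), the estimates obtained so far do not show that $D_N$ is large with probability bounded away from zero. This is remedied by choosing levels at which $V$ behaves like a power.

**Proposition 4.3.** *Assume that $r\ge1$, and let $T\ge2$. There are integers $N_k=2^{k(1+o(1))}$ and reals $y_k=N_k^{\theta+o(1)}$ with the following property. For all large $k$, outside a set of pairs $(L,\alpha)$ of $\mathbb P$-measure $O(1/T)$, the set*
$$\{x:|D_{N_k}(x)|\ge y_k\}$$
*has measure $\gg T^{-6}$. The implicit constants do not depend on $T$.*

*Proof.* Write $p=p_r$, which lies in $(1,2)$. Fix $\eta>0$ with $1<p-\eta$ and $p+\eta<2$.

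*Step 1: choice of the level.* Put $\lambda_0=2^{-k/p}$ and consider, for $y>0$, the function
$$H(y)=V(y)\,y^p\exp\big(-\eta\,|\log(y/\lambda_0)|\big).$$
It is bounded, by (1.1). Choose $\lambda$ with $H(\lambda)\ge\frac12\sup H$.

Then $H(\lambda)\ge H(\lambda_0)/2\gg1$. The upper bound in (1.1) therefore forces $\lambda=\lambda_0^{1+o(1)}$. The choice of $\lambda$ also gives
$$V(\lambda y)\le2V(\lambda)\,y^{-p}\max\{y,1/y\}^\eta\qquad(y>0).$$
Integrating over level sets, one obtains
$$\int_{\mathbb R^n}\min\left\{\frac{|\widehat\chi_K|}\lambda,\frac{|\widehat\chi_K|^2}{\lambda^2}\right\}=\int_0^12yV(\lambda y)\,dy+\int_1^\infty V(\lambda y)\,dy\ll V(\lambda).\tag{4.2}$$

Set $N=N_k=\lfloor V(\lambda)/T^2\rfloor$ and $y_k=N\lambda/\pi$. By (1.1), these have the stated sizes.

*Step 2: a lower bound in $L^1$.* Let $E=\{|\widehat\chi_K|>\lambda\}$, which is symmetric about the origin, and let $J=\lfloor V(\lambda)/T\rfloor$. According to the value of $\xi_2/\xi_1$, divide $E\cap\{\xi_1>0\}$ into $J$ parts of equal volume.

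Each part has volume at least $T/2$. By Lemma 4.2, it is missed by $L^*$ with probability $O(1/T)$. By Markov's inequality, outside a set of lattices of measure $O(1/T)$, at least $J/2$ parts are met.

For such a lattice, $E$ contains $J/2$ pairwise nonparallel vectors $\xi$ of $L^*$. The events $\|\xi\cdot\alpha\|\le1/(2N)$ are pairwise independent, each of probability $1/N$. By Chebyshev's inequality, they all fail with probability $O(N/J)=O(1/T)$.

In view of (4.1), outside a set of $\mathbb P$-measure $O(1/T)$,
$$\|D_N\|_1\ge2y_k.\tag{4.3}$$

*Step 3: an upper bound in $L^2$.* For $u>0$ and $z$ uniform modulo $1$, a direct integration gives
$$\mathbb E\min\big\{1,\ u^2N^{-2}|S_N(z)|^2\big\}\ll N^{-1}\min\{u,u^2\}.$$
Apply this with $u=|\widehat\chi_K(\xi)|/(T^3\lambda)$ and $z=\xi\cdot\alpha$, and sum over $\xi\in L^*\setminus\{0\}$. Parseval's identity, the subadditivity of $\min\{1,\cdot\}$, Siegel's formula and (4.2) give
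$$\mathbb P\big(\|D_N\|_2>T^3N\lambda\big)\le\mathbb E\min\left\{1,\frac{\|D_N\|_2^2}{(T^3N\lambda)^2}\right\}\ll\frac{V(\lambda)}{NT^3}\ll\frac1T.$$

Suppose that (4.3) holds and that $\|D_N\|_2\le T^3N\lambda$. By the Paley–Zygmund inequality, $|D_N|\ge y_k$ on a set of measure at least
$$\frac{\|D_N\|_1^2}{4\|D_N\|_2^2}\gg T^{-6}.$$
This proves the proposition. ∎

*Deduction of Theorem 1.3 from Propositions 4.1 and 4.3.*

(1) The upper bound is part of Proposition 4.1. For the lower bound, recall that the translation by $\alpha$ is almost surely ergodic.

Suppose first that $r\ge1$, and fix $T$. The pairs $(L,\alpha)$ for which the conclusion of Proposition 4.3 holds for infinitely many $k$ have measure $1-O(1/T)$. For such a pair, the points $x$ with
$$\limsup_{N\to\infty}\frac{\log|D_N(x)|}{\log N}\ge\theta$$
form a set of positive measure. This set is invariant, because $\theta>0$ and $D_N(x+\alpha)-D_N(x)$ is bounded. It therefore has full measure. It remains to let $T$ tend to infinity.

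Suppose now that $r=0$. The nonzero analytic function $\widehat\chi_K$ vanishes only on a null set. By Siegel's formula, $f_L$ is almost surely nonconstant. By Birkhoff's theorem, the averages of $|D_{N+1}(x)-D_N(x)|$ tend to a positive limit. Thus $D_N(x)$ does not tend to $0$, and the upper limit is at least $0=\theta$.

(2) If $a_N\ge N^{\theta+\varepsilon}$ infinitely often, part (1) forces the limit law to be the Dirac mass at $0$. Hence $a_N\le N^{\theta+o(1)}$. When $r=0$, the converse inequality follows from $a_N\ge a_1>0$.

Let $r\ge1$. By absolute continuity, $T$ can be fixed so large that the exceptional sets in Proposition 4.3 have probability at most $1/2$. Then $|D_{N_k}|\ge y_k$ with probability bounded away from $0$. Since the sequence $D_N/a_N$ is tight, $a_{N_k}\gg y_k$.

For each large $N$ there is an index $k$ with $N^{1-o(1)}\le N_k\le N$. Monotonicity gives $a_N\ge a_{N_k}\ge N^{\theta-o(1)}$. ∎

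# 5. Generic Lattices

The last two theorems follow by combining Theorem 1.1 with Lemma 4.2. Throughout, $\varepsilon>0$ is arbitrary and $p\in(p_r,2)$ is close to $p_r$.

*Proof of Theorem 1.4.* The function $\Delta_t$ has mean zero. Its Fourier coefficient at $\xi\in L^*\setminus\{0\}$ has modulus $t^n|\widehat\chi_K(t\xi)|$.

Let $T$ be a power of $2$. For all $t\in[T,2T]$ simultaneously, the Hausdorff–Young inequality gives
$$\|\Delta_t\|_q^p\ll T^{np}\sum_{\xi\in L^*\setminus\{0\}}\Phi_K(T\xi)^p.$$
By Siegel's formula, the sum has mean $T^{-n}\|\Phi_K\|_p^p$, which is $O(T^{-n})$ by Theorem 1.1. By the Borel–Cantelli lemma, the sum is almost surely $O(T^{-n+\varepsilon})$. Hence
$$\|\Delta_t\|_q\ll t^{n(1-1/p)+\varepsilon}.$$
Letting $p\to p_r$ and $\varepsilon\to0$ proves the upper bound.

For the lower bound, define $\lambda$ by $\lambda^{-p_r}=T^{n+\varepsilon}$. By (1.1), the set
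$$\{\xi\ne0:|\widehat\chi_K(T\xi)|>\lambda\}$$
has volume $\gg T^\varepsilon$. Lemma 4.2 and the Borel–Cantelli lemma show that, almost surely, $L^*$ meets this set for all large powers $T$ of $2$. For these values,
$$\|\Delta_T\|_1\ge T^n\lambda=T^{n\theta-\varepsilon/p_r}.$$
The theorem follows. ∎

*Proof of Theorem 1.5.* As $\sigma_\Gamma$ is monotonic, it suffices to let $\rho$ run through the negative powers of $2$.

Since $p<2$, Siegel's formula in dimension $d+n$ gives
$$\int_{X_{d+n}}\sigma_\Gamma(\rho)^{p/2}\,d\mu_{d+n}(\Gamma)\ll\rho^d\,\|\widehat\chi_K\|_p^p\ll\rho^d.$$
Almost surely, therefore, $\sigma_\Gamma(\rho)\ll\rho^{2(d-\varepsilon)/p}$.

Conversely, define $\lambda$ by $\lambda^{p_r}=\rho^{d+\varepsilon}$. By (1.1), the set
$$\{(\zeta,\xi)\ne0:|\zeta|\le\rho,\ |\widehat\chi_K(\xi)|>\lambda\}$$
has volume $\gg\rho^{-\varepsilon}$. By Lemma 4.2 and the Borel–Cantelli lemma, it almost surely meets $\Gamma^*$ for all small $\rho$. Then
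$$\sigma_\Gamma(\rho)\ge\lambda^2=\rho^{2(d+\varepsilon)/p_r}.$$
Since $2d/p_r=d+d/(r+1)$, the two bounds prove the theorem. ∎
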